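# Spaces of rational curves: stable topology and Geometric Manin's Conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Gao [Gao] determined the thin maps that must be discarded in Manin's conjecture for the Batyrev–Tschinkel fivefold
$$X_{BT}=\{x_0y_0^3+x_1y_1^3+x_2y_2^3+x_3y_3^3=0\}\subset\mathbb P^3\times\mathbb P^3 .$$
The underlying question is whether what remains behaves as Manin predicts. For curves on a complex Fano manifold this has two parts [LT26]. Geometric Manin's Conjecture says that exactly one family remains in each sufficiently positive class. The Cohen–Jones–Segal conjecture [CJS] says that the topology of the space of curves approaches that of the space of continuous maps.

Throughout, $X$ is a smooth projective rationally connected complex variety of dimension $n$. Degree means anticanonical degree unless stated otherwise.

A *thin map* is a morphism $Y\to X$ from a smooth projective variety that is generically finite onto its image and is not birational. A component of $\operatorname{Mor}(\mathbb P^1,X)$ is a *Manin component* if its general member lifts to no thin map. For classes interior to the nef cone, this agrees with the definition of Lehmann and Tanimoto (Remark 5.2). For Fano $X$ we consider two statements.

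**(GMC)** There is a class $\alpha_0$ such that every $\alpha\in H_2(X,\mathbb Z)$ with numerical class in $\alpha_0+\operatorname{Nef}_1(X)$ is the class of exactly one Manin component.

**(MBB)** Every free rational curve of sufficiently large degree deforms, as a stable map, to a union of two nonconstant free curves.

The first is [Ta26, Conjecture 3.23] for the trivial fibration over $\mathbb P^1$, since homological and algebraic equivalence of one-cycles agree [HW]. It gives exactly $|\operatorname{Br}X|$ Manin components in each such numerical class. The second is Movable Bend-and-Break [BLRT].

### Previous results

The Cohen–Jones–Segal property is known for special varieties, often with a range of stability. These include projective spaces [Se], toric varieties [Gu], flag varieties and other varieties with a dense solvable orbit [BHM], and some del Pezzo surfaces (see [DLTT]).

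For arbitrary rationally connected $X$, Du–Guo–Xie proved Runge approximation [DGX]. Hu–Wu proved that one-cycles modulo algebraic equivalence form the group $H_2(X,\mathbb Z)$ [HW]; see also [TX] and arXiv:2612.11775.

(MBB) is known in dimension at most three [BLRT]. Geometric Manin's Conjecture is known for homogeneous and toric varieties, and in dimension or coindex at most three (see [BJ] and the survey in [Ok]). It is also known for general hypersurfaces of index at least three [RY], and for smooth hypersurfaces whose degree is small compared with their dimension [BV, BS]; see also [Mi].

### New results

Fix a very general point $x\in X$. Let $R$ be the space of holomorphic maps $f:\mathbb P^1\to X$ with $f(\infty)=x$, and let $R_\alpha$ be its part of class $\alpha$.

**Theorem A (stable Cohen–Jones–Segal conjecture).** *Let $X$ be any smooth projective rationally connected variety. There is a component $v$ of $R$ such that, for every $\alpha\in H_2(X,\mathbb Z)$, the mapping telescope of the gluing maps*
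$$R_\alpha\to R_{\alpha+[v]}\to R_{\alpha+2[v]}\to\cdots$$
*is weakly equivalent to a component $\Omega_0^2X$ of the double loop space. In particular, for all $i$,*
$$\varinjlim_N H_i(R_{\alpha+N[v]},\mathbb Z)\cong H_i(\Omega^2_0X,\mathbb Z).$$

**Theorem B.** *For every Fano manifold, (MBB) implies (GMC).*

Previously, (MBB) was known to imply a polynomial bound for the number of free components [LT19].

Let $\Gamma_j\subset X\times X$ be the union of the diagonal and the set of pairs joined by a chain of rational curves of total degree at most $j$. For $1\le j\le n+1$, its expected dimension is at most $n+j-1$.

**Theorem C.** *Let $X$ be a Fano manifold with $\dim\Gamma_j<n+j$ for $1\le j\le n-2$. Then every free rational curve of degree at least $n+2$ deforms to a union of two nonconstant free curves.*

Lines in $\mathbb P^n$ show that the bound $n+2$ is optimal.

**Theorem D.** *(GMC) holds for the following varieties.*

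1. *Every smooth complete intersection of dimension at least three and index at least two. If the index is at least three, the free curves of each degree form an irreducible family.*
2. *A general complete intersection of dimension at least three, index one and codimension at most two.*
3. *The fivefold $X_{BT}$. Moreover, its free curves of bidegree $(a,b)$ form an irreducible family for all $a,b\gg0$.*
4. *Every Fano manifold whose non-free rational curves cover a set of dimension at most $n/2$.*

I do not prove (MBB) for all Fano manifolds, and Theorem A gives no range of stability.

The idea of correcting a continuous map by grafting many spheres goes back to Taubes and Donaldson; see [Go, DGX, HW]. Here the spheres are inserted all at once, by a map $z\mapsto\Phi(z)(z^N)$, where $\Phi$ is a loop of very free curves. The sliding and monodromy arguments follow ideas of Kollár [Ko00].

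## 2. Gluing free curves

Fix a countable algebraically closed field $k\subset\mathbb C$ over which $X$ is defined. A point of a $k$-variety is *generic* if it lies on no proper closed $k$-subvariety. We take $x$ generic. Constant maps count as free. We use the following standard facts [Ko96, II.3 and IV.3].

- Every rational curve through a generic point is free.
- The free maps of degree $d$ form a smooth space of dimension $d+n$. Evaluation at one point is a submersion on it.
- On very free maps, evaluation at two points is a submersion, as is taking the 1-jet at one point.
- A general deformation of a free curve avoids a given subset of codimension two and is transverse to a given reduced divisor.
- Every point of $X$ lies on a very free curve.

Also, $X$ is simply connected, so $\pi_2(X)=H_2(X,\mathbb Z)$.

**Lemma 2.1.** *Let $E\to B$ be a submersion of Banach manifolds, that is, locally a projection. Let $T$ be a compact metric space, $T_0\subset T$ a closed subset, and $b:T\to B$ a continuous map. Every lift of $b|_{T_0}$ extends to a lift on a neighbourhood of $T_0$.*

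*Proof.* In a product chart this is the Tietze–Dugundji extension theorem. In general, cover $T_0$ by finitely many pieces mapped into product charts, and extend over one piece at a time. ∎

### Smoothing

Let $\mathcal C\to B$ be a family of nodal genus zero curves with marked points $p_1,\dots,p_r$. The map $\operatorname{Mor}_B(\mathcal C,X)\to B\times X^r$ is a submersion at $F$ if $H^1(F^*T_X(-\sum p_i))=0$. If all components of $F$ are free, this holds for $r=1$. It holds for $r=2$ if, in addition, the component carrying $p_1$ is very free. By Lemma 2.1, a compact family of such maps follows any small deformation of its domains, with unchanged values at the marked points.

For a Zariski open set $U\ni x$, let $R(U)\subset R$ consist of the maps into $U$. Consider a rooted tree of parametrized lines, each child being attached by its point $\infty$ to a point $a\in\mathbb C$ of its parent. Smooth the nodes by
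$$z_{\rm parent}-a=\varepsilon z_{\rm child},\qquad\varepsilon>0 .$$
Take a family of maps from such trees to $U$, indexed by a compact space $Q$, with free components and with value $x$ at the root's point $\infty$. Smoothing gives an element of the set $[Q,R(U)]$ of free homotopy classes. By Lemma 2.1 this element is independent of choices, is invariant under homotopy of the family, and can be computed one node at a time. The construction is compatible with the evident one for continuous maps.

We need two cases.

- $f+g$ is the smoothing of a constant root with children $f$ and $g$. This operation is commutative, since the attaching points can be exchanged. It is associative, since constant components can be smoothed first.
- If $c(0)=c(\infty)=x$, then $c\#f$ is the smoothing of the root $c$ with $f$ attached at $0$.

Put $\bar c(z)=c(1/z)$. For holomorphic or continuous families $f$ we have
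$$\bar c\,\#\,(c\#f)=f+\bar c+\bar c .\tag{1}$$
Indeed, the first node is smoothed by $\bar c(z+\varepsilon/z)$. The maps $\bar c(\lambda(z+\varepsilon/z))$ all send $0$ and $\infty$ to $x$. As $\lambda\to+\infty$ they degenerate to a constant root with two children $\bar c$.

### The monoid of components

Let $S=\pi_0(R)$, a commutative monoid. Pointed stable maps through $x$ with free components form a smooth orbifold in which irreducible curves are dense, so $S$ is also its set of irreducible components. Hence $G=\operatorname{Aut}(\mathbb C/k(x))$ acts on $S$ by monoid automorphisms, with finite orbits.

The orbits correspond to the components $M(s)$ of the space of all free maps. An element $s$ is *invariant* exactly when evaluation $M(s)\to X$ has irreducible general fibres. A degree $m$ cover of a curve in $M(s)$ lies in $M(ms)$: take a polynomial $p$ with $m$ simple roots and let $\lambda\to\infty$ in $f(\lambda p(z))$.

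For $t\in S$, the components of the fibres of $M(t)\to X$ form a connected finite étale cover $Y_t$ of a dense open set $X_t\subset X$ defined over $k$. Its fibre over $x$ is the orbit $Gt$.

**Lemma 2.2.** *Let $f\in s$. Attaching a curve of $M(t)$ anywhere on $f$ and smoothing gives the class $s+t'$ for some $t'\in Gt$. If $f^*Y_t$ is connected, then $s+t'=s+t$ for every $t'\in Gt$.*

*Proof.* The space $\{(a,g):g\in M(t),\ g(\infty)=f(a)\}$ is smooth over $\mathbb P^1$. Its connected components are therefore those of $f^*Y_t$, and each meets the fibre over $a=\infty$. The class of the smoothing is constant on each component. As $a\to\infty$, the pointed stable map tends to a constant root with children $f$ and $g$. ∎

Consequently, a tree with components in $M(s_i)$, all $s_i$ invariant, smooths into $M(\sum s_i)$. To see this, deform it to pass through $x$ and use induction on the number of components.

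**Lemma 2.3.** *Let $s$ be invariant, and let $f,g\in M(s)$ be very free with $f(0)=g(0)=y$. Then $f(z^2)$ and $g(z^2)$ are joined by a path of very free maps sending $0$ to $y$.*

*Proof.* Work in the smooth space of pointed stable maps through $y$ with free components. Since $f$ and $g$ are very free, we may deform them to meet $X_s$. Start with their union at $y$, and slide $g$ along $f$ to a point of $X_s$. The fibre of $M(s)$ over this point is connected, so $g$ can be deformed to a copy of $f$.

The result is a degenerate double cover of $f$. Thus the union lies in the component of $f(z^2)$, and by symmetry in that of $g(z^2)$. The very free curves form a Zariski open, hence connected, subset of this component. ∎

## 3. Lifting families of points to families of curves

Let $v\in S$ be invariant, with very free general member. Let $M_N$ be the set of very free maps in $M(Nv)$. Let $U=U_v$ be the union of their images over all $N$. It is Zariski open and defined over $k$. Theorem A will follow from the next statement.

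**Theorem 3.1.** *Let $Q$ be a finite complex.*

1. *For every $F:Q\to\Omega^2U$, some $F+Nv$ is homotopic to a map into $R(U)$.*
2. *If $f_0,f_1:Q\to R(U)$ are homotopic in $\Omega^2U$, then $f_0+Nv=f_1+Nv$ in $[Q,R(U)]$ for some $N$.*

Replacing $v$ by a multiple, we may assume that the curves of $M_1$ cover $U$. Evaluation maps need not be fibrations, and the following proposition is our substitute.

**Proposition 3.2.** *Let $Q$ be a compact metric space and $H:Q\to U$ a null-homotopic map. For some $N$ there is a continuous $f:Q\to M_N$ with $f_q(\infty)=x$ and $f_q(0)=H(q)$.*

*Proof.* Some constant map has such a lift, and $U$ is connected. So it suffices to show that liftability is invariant under homotopy.

*Step 1: elementary moves.* Let $\sigma:V\to M_1$ be a local section of evaluation at $0$. Let $w:Q\to[0,\infty)$ be continuous, with support in $O=H^{-1}(V)$. An *elementary move* replaces $H$ on $O$ by
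$$H'(q)=\sigma(H(q))(w(q)).$$

Homotopic maps differ by finitely many elementary moves. Indeed, near any point of $U$ there are $2n$ sections whose curves have $\mathbb R$-independent derivatives at $0$. By the inverse function theorem, moving along these in turn gives a local real chart. Subdivide the homotopy in time and by a partition of unity on $Q$, so that each change is small and takes place in one such neighbourhood. Write the change in this chart. Finally, split each coordinate into its positive and negative parts, reparametrizing by $u\mapsto-u$ for the latter.

So suppose that $f:Q\to M_N$ lifts $H$, and that $H'$ is obtained by one elementary move. Put $c_q(u)=\sigma(H(q))(u^{2N})$ for $q\in O$, and replace $w$ by $w^{1/2N}$. Then $H'(q)=c_q(w(q))$.

*Step 2: curves defined over all of $Q$.* By Lemma 2.3, for each $q\in\operatorname{supp}w$ there is a path from $c_q$ to $f_q(u^2)$ in the fibre of $M_{2N}$ over $H(q)$. By Lemma 2.1 this path extends to nearby $q$. Using cutoff functions and compactness, we obtain maps
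$$c^1,\dots,c^m:Q\to M_{2N},\qquad c^j_q(0)=H(q),$$
and open sets $O_j\subset O$ covering $\operatorname{supp}w$, with $c^j=c$ on $O_j$.

Write $w=\sum w_j$, with $w_j\ge0$ supported in $O_j$. Choose $\chi_j:Q\to[0,1]$ equal to $0$ on $\operatorname{supp}w_j$ and to $1$ outside $O_j$.

*Step 3: a family of trees.* Choose distinct complex numbers $\zeta_j$ of modulus one and a small $\eta>0$. Put
$$a_j=\zeta_j(\chi_j+\eta),\qquad \phi_q(z)=\sum_j\frac{a_jw_j}{a_j-z}.$$
Then $\phi_q(\infty)=0$ and $\phi_q(0)=w(q)$. Define $C_q\subset\mathbb P^1\times(\mathbb P^1)^m$ by the equations $(a_j-z)u_j=a_jw_j$. It consists of a main line, with a tooth at $a_j$ whenever $w_j(q)=0$.

Map the main line, and the teeth with $\chi_j\le\frac12$, by $c_q(\sum u_j)$. For $q\notin O$ there are no such teeth, and we map the main line constantly to $H(q)$.

On the set $\{\chi_j\ge\frac12\}$, the value $\phi_q(a_j)$ tends uniformly to $0$ with $\eta$. So for small $\eta$, Lemma 2.1 gives a perturbation of $c^j$ on this set with two properties: its value at $0$ is the value of the main line at $a_j$, and it equals $c_q(\phi_q(a_j)+u)$ where $\chi_j=\frac12$. Use it on the $j$-th tooth.

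We now have a continuous family of maps $C_q\to U$ with free components, sending $z=\infty$ to $H(q)$ and $z=0$ to $H'(q)$. Attach it by $z=\infty$ to the point $0$ of $f_q$. Smooth this node, and replace each $w_j$ by $w_j+\eta'$ in the equations of $C_q$, with $\eta'>0$ small. All domains become smooth.

Since $f_q$ is very free, the maps follow this deformation with values $x$ and $H'(q)$ at the two marked points, and they are very free. By the consequence of Lemma 2.2, they lie in $M_{(2m+1)N}$. ∎

## 4. Proof of Theorem A

**Proposition 4.1.** *Let $Q_0\subset Q$ be a pair of finite complexes, and let $F:Q\to\Omega^2U$ satisfy $F(Q_0)\subset R(U)$. Then there are a curve $c$ in some $M_N$, with $c(0)=c(\infty)=x$, and a map $f:Q\to R(U)$ such that*
$$f\simeq c\#F\ \text{ in }\Omega^2U,\qquad f|_{Q_0}\simeq c\#F|_{Q_0}\ \text{ in }R(U).$$

*Proof. Step 1: loops of curves.* The maps holomorphic on $|z|<2$ form a subspace of $\Omega^2U$ whose inclusion is a homotopy equivalence. To see this, precompose with a homotopy of radial self-maps of the sphere that equal $z\mapsto tz$ on this disc. After a homotopy relative to $Q_0$, we may therefore assume that every $F_q$ is holomorphic on $|z|<2$.

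Let $\widehat Q=Q\cup(Q_0\times[0,1])$, with $(q,1)$ identified with $q$. Put $F_{(q,\varepsilon)}(z)=F_q(z/\varepsilon)$. For $z\ne0$ this is continuous up to $\varepsilon=0$, where it equals $x$.

Let $\Delta=\{1\le|z|\le\infty\}$. The map $F:\widehat Q\times\Delta\to U$ equals $x$ on the set $Z$ where $\varepsilon=0$ or $z=\infty$. Radial contraction shows that the induced map on the quotient by $Z$ is null-homotopic. Proposition 3.2 gives a map $\widetilde F:\widehat Q\times\Delta\to M_L$, equal to a constant $c_0$ on $Z$, with
$$\widetilde F_q(z)(0)=F_q(z),\qquad\widetilde F_q(z)(\infty)=x.\tag{2}$$

*Step 2: analytic loops.* Embed $\{g\in M_L:g(\infty)=x\}$ real-analytically in a Euclidean space. Approximate the loops $\widetilde F_q|_{S^1}$ by their Fejér means of one high order. Then project the value at $z$ to the nearest point of the fibre $\{g(0)=F_q(z)\}$. This projection is real-analytic in the point and in $F_q(z)$, because evaluation is a submersion.

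The resulting loops $\Phi_q$ extend holomorphically to a neighbourhood of a common annulus $A=\{\rho^2\le|z|\le\rho^{-2}\}$, continuously in $q$. They satisfy (2), and they are homotopic to the original loops through loops satisfying (2). They equal $c_0$ when $\varepsilon=0$.

*Step 3: matching equations.* Put $D_-=\{|z|\le\rho\}$, $D_+=\{|z|\ge\rho^{-1}\}$ and $A_\pm=A\cap D_\pm$. For one of these domains $K$ and a complex manifold $Y$, let $\mathcal O(K,Y)$ be the space of continuous maps that are holomorphic in the interior. It is a complex Banach manifold, whose tangent space at $g$ consists of the sections of $g^*TY$ of the same kind [Fo].

Now let $Y$ be the manifold of all free maps $\mathbb P^1\to U$. Take unknowns
$$g\in\mathcal O(D_-,Y),\qquad\Phi\in\mathcal O(A,M_L),\qquad h\in\mathcal O(D_+,U)\ \text{ with }h(\infty)=x,$$
and parameters $\theta,\xi_-\in\mathcal O(A_-,\mathbb C)$ and $\xi_+\in\mathcal O(A_+,\mathbb C)$. Impose the equations
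$$g(z)(1/\theta(z))=\Phi(z)(\xi_-(z))\ \text{ on }A_-,\qquad h(z)=\Phi(z)(1/\xi_+(z))\ \text{ on }A_+ .\tag{3}$$
There are two compact families of solutions with $\xi_\pm=0$, $h=x$, and $\Phi$ from Step 2:

- (i) over $Q_0\times[0,1]$, take $\theta=\varepsilon/z$ and $g(z)=F_q$ for all $z$;
- (ii) over $Q$, take $\theta=1/z$ and let $g(z)$ be the constant curve at $F_q(z)$.

At each of these solutions, the linearization of (3) in the unknowns has a bounded right inverse. To check this, put $\gamma(z)=\Phi(z)(0)$, which extends holomorphically over the disc $D_-\cup A$. Freeness makes $g^*TY\to\gamma^*TU$ surjective on $D_-$. Very freeness makes
$$\Phi^*TM_L\to\gamma^*TU\oplus T_xU$$
surjective on $A$. Both surjections split holomorphically, and $\gamma^*TU$ is trivial. It remains to write a vector-valued function on $A_\pm$ as a difference of functions on $D_\pm$ and on $A$, the function on $D_+$ vanishing at $\infty$. The Laurent decomposition does this boundedly.

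By the implicit function theorem, near (i) and (ii) the solution space is a manifold submersing onto the space of parameters $(\theta,\xi_-,\xi_+)$.

*Step 4: holomorphic spheres.* Take $\xi_-=z^N$ and $\xi_+=z^{-N}$. These tend to $0$ on $A_-$ and $A_+$ respectively. A solution of (3) with $\theta=\varepsilon/z$ and $\varepsilon>0$ defines a holomorphic sphere, given by
$$g(z)(z/\varepsilon)\ \text{ on }D_-,\qquad\Phi(z)(z^N)\ \text{ on }A,\qquad h(z)\ \text{ on }D_+ .$$
For $\varepsilon=0$ it defines a root with the child $g(0)$ attached at $0$, and the spheres for $\varepsilon>0$ smooth this tree.

Put $c(z)=c_0(z^N)$. We apply Lemma 2.1 three times, treating $N\in\mathbb N\cup\{\infty\}$ as an additional compact parameter. This gives solutions for all large $N$ that converge to (i) or (ii).

First, over $Q_0\times\{0\}$, take $\Phi=c_0$ and $h=c|_{D_+}$. Choose $g$ near the constant map $F_q$ with $g(z)(\infty)=c(z)$. This is possible because $\mathcal O(D_-,Y)\to\mathcal O(D_-,U)$ is a submersion there. The resulting tree has root $c$, and its child $g(0)\in R(U)$ is close to $F_q$.

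Second, extend these solutions over $Q_0\times[0,1]$, near (i). At $\varepsilon=1$ the spheres represent $c\#F|_{Q_0}$.

Third, at $\varepsilon=1$ replace each $g(z)$ by the constant curve at $g(z)(z)$. This does not change the spheres, and it gives solutions near (ii) over $Q_0$. Extend them over $Q$. We obtain $f:Q\to R(U)$ with the required restriction to $Q_0$.

*Step 5: the homotopy class.* For $1\le r\le\infty$, define a continuous sphere $W_{q,r}$ from a disc and a cylinder. On the disc use $F_q|_{|z|\le r}$. On the cylinder use
$$(\zeta,t)\in S^1\times[0,\infty]\ \longmapsto\ \widetilde F_q(r\zeta)(t\zeta^N).$$
By (2), the two pieces match at $t=0$, and the end $t=\infty$ maps to $x$.

For large $N$, the map $f_q$ is uniformly close to $F_q$ on $D_-$, to $\Phi_q(z)(z^N)$ on $A$, and to $x$ on $D_+$. Rescale the radial part of $z^N$, contract the argument of $\Phi_q$ to $S^1$, and undo Step 2. This gives a homotopy from $f$ to $W_{\cdot,1}$. Finally, $W_{\cdot,\infty}$ represents $c\#F$. ∎

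*Proof of Theorem 3.1.* If $c\in M_N$, then $\bar c$ lies in the component $Nv$, by invariance. For part 1, apply Proposition 4.1 with $Q_0=\emptyset$. By (1), the holomorphic family $\bar c\#f$ represents $F+2Nv$.

For part 2, apply the proposition to a homotopy on $(Q\times[0,1],Q\times\{0,1\})$. We get $c\#f_0=c\#f_1$ in $[Q,R(U)]$. By (1), $f_0+2Nv=f_1+2Nv$. ∎

*Proof of Theorem A.* Choose finitely many components whose very free members cover $X$. Let $v$ be the sum of all elements of the corresponding orbits. Any $y\in X(k)$ lies on one of these very free curves, which can be deformed, fixing $y$, to pass through $x$. Attach the other summands of $v$ and smooth, fixing $x$ and $y$. This shows that $y\in U_v$. Hence $U_v=X$.

Each component of $R$ has the homotopy type of a finite complex, so adding $v$ is induced by a self-map of $R$. By Theorem 3.1, the resulting map from the telescope to $\Omega_0^2X$ is bijective on free homotopy classes of maps from finite complexes. The target is a connected H-space, so this map is a weak equivalence. ∎

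## 5. Proof of Theorem B

Now let $X$ be Fano. Call a class *interior* if it lies in the interior of $\operatorname{Nef}_1(X)$. A curve of interior class meets every divisor.

**Lemma 5.1.** *A component of interior class is a Manin component if and only if it is the closure of $M(s)$ with $s$ invariant. In that case $s+t=s+t'$ for all $t\in S$ and $t'\in Gt$.*

*Proof.* A component without free curves sweeps out a proper subvariety. If $s$ is not invariant, then $M(s)\times\mathbb P^1\to X$ factors through a finite cover of degree greater than one. In both cases the general curve lifts to a thin map.

Suppose $s$ is invariant, and let $X^\circ\subset X$ be a dense Zariski open set. Let $M^\circ\subset M(s)$ consist of the curves that meet $X\setminus X^\circ$ transversally, and only at smooth points of codimension one. Put
$$E=\{(f,z):f\in M^\circ,\ f(z)\in X^\circ\}.$$
The map $E\to M^\circ$ is a fibre bundle. The map $\pi_1(E)\to\pi_1(X^\circ)$ is surjective, because $E\to X^\circ$ has connected general fibres.

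So the image of $\pi_1(f^{-1}X^\circ)$ in $\pi_1(X^\circ)$ is normal. It contains a loop around every boundary divisor, and these loops normally generate because $X$ is simply connected. Thus the image is everything, and connected covers of $X^\circ$ pull back to connected covers under $f$.

Hence $f$ lifts to no such cover of degree greater than one. The last assertion follows from Lemma 2.2 with $X^\circ=X_t$. ∎

**Remark 5.2.** The definition in [Ta26, Definitions 3.20–3.21] discards only certain thin maps. They include all thin maps with Fujita invariant at least $1$, except for some Galois covers. For interior classes this gives the same Manin components.

Indeed, suppose a component lifts to a covering family of curves $C$ on $\pi:Y\to X$. Comparing dimensions gives $(K_Y-\pi^*K_X)\cdot C\le0$, so the Fujita invariant of $Y$ is at least $1$. If $\pi$ is dominant, then $C$ misses the ramification divisor. If $\pi$ were also Galois, the image of $C$ would miss the nonzero branch divisor, which is impossible for an interior class. The proof of Lemma 5.1, applied to graphs, shows that thin maps to $X\times\mathbb P^1$ discard nothing more.

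**Lemma 5.3.** *Let $w\in S$ be invariant, of interior class. For every $t\in S$, some multiple of $w$ lies in $t+S$.*

*Proof.* We first show that a multiple of $w$ is very free. For generic $y$, the curves of $M(Nw)$ through $y$ sweep out an irreducible subvariety. These subvarieties increase with $N$, so they stabilize to some $Z_y$. If a generic point $y'$ lies on one of these curves, attaching curves at $y'$ shows that $Z_{y'}\subset Z_y$. The two have the same dimension, so they are equal.

Thus $y\mapsto Z_y$ is a rational map from $X$ to its Chow variety that contracts the general curve of $M(w)$. This curve avoids the indeterminacy locus and meets every divisor, so the map is constant. Hence $Z_x=X$, and the general curve in some $Nw$ is very free [Ko96, II.3.10]. Replace $w$ by this multiple.

The complement of $U_w$ contains no divisor. Therefore $\pi_2(U_w)=\pi_2(X)$, and every element of $S$ has a representative in $R(U_w)$. By Theorem 3.1(1), there is $t'\in S$ with $[t']=N[w]-[t]$. By Theorem 3.1(2), $t+t'+N'w=(N+N')w$ for some $N'$. ∎

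*Proof of Theorem B.* By (MBB) and Lemma 2.2, every element of $S$ of large degree has a conjugate that is a sum of two nonzero elements. It is then such a sum itself. There are finitely many elements of bounded degree, so **$S$ is finitely generated**. This is all that we use.

*Cancellation.* Take $v$ as in Theorem A. By Theorem 3.1 with $Q$ a point, inverting $v$ in $S$ gives $H_2(X,\mathbb Z)$. Since $\mathbb Z[S]$ is noetherian, the kernel of its localization at $v$ is killed by one power of $v$. So there is a multiple $s_0$ of $v$ such that $[s]=[t]$ implies $s+s_0=t+s_0$.

Thus $I=s_0+S$ injects into $H_2(X,\mathbb Z)$. The set $I$ is $G$-stable, and conjugate elements have the same homology class. Hence every element of $I$ is invariant.

*Existence.* The cone $\mathcal C\subset\operatorname{Nef}_1(X)$ spanned by $S$ is rational polyhedral and has full dimension. Suppose it is not the whole nef cone. Then some $s\in S$ has an interior class lying on the boundary of $\mathcal C$. Let $w$ be the sum of the orbit of $s$, and choose $t\in S$ with class in the interior of $\mathcal C$. Lemma 5.3 puts $w$ in the interior of $\mathcal C$, a contradiction.

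So $\mathcal C=\operatorname{Nef}_1(X)$. Every nef class in $H_2(X,\mathbb Z)$ is then the sum of a class from $S$ and an element of a fixed finite set. Adding one large multiple of $[v]$ moves this finite set into the image of $I$. Hence the image of $I$ contains every class lying over a translate of the nef cone. By Lemma 5.1, each such interior class carries a Manin component.

*Uniqueness.* By Dickson's lemma, $S\setminus I$ is a finite union of sets $t+\langle\Sigma\rangle$, where $\Sigma$ is a subset of a finite generating set. Let $\sigma$ be the sum of the elements of $\Sigma$.

Suppose $\sigma$ has interior class, and $t+\langle\Sigma\rangle$ contains an invariant element $s$ of interior class. Let $w$ be the sum of the orbit of $\sigma$, and let $m$ be the size of this orbit. Lemmas 5.1 and 5.3 give
$$s+Nm\sigma=s+Nw\in I$$
for some $N$. This contradicts $t+\langle\Sigma\rangle\subset S\setminus I$.

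If $\sigma$ does not have interior class, then all of $\Sigma$ lies in a proper face of the nef cone. So the Manin components not coming from $I$ have classes in finitely many translates of proper faces. A sufficiently deep translate of the nef cone avoids all of these. Since $I$ injects into homology, (GMC) follows. ∎

## 6. Proof of Theorem C

**Lemma 6.1.** *Let $j\ge1$ be minimal with $\dim\Gamma_j\ge n+j$. Let $(p,q)$ be a generic point of a component of that dimension. Then $p$ and $q$ both lie on non-free rational curves. In particular, $j\le n-2$.*

*Proof.* Suppose the first curve of a chain from $p$ to $q$ is free, of degree $d_1$. Let $p'$ be the point where the chain leaves it. Then $(p',q)\in\Gamma_{j-d_1}$. Free curves of degree $d_1$ through $p'$ sweep out dimension at most $d_1-1$. Therefore
$$\dim\Gamma_j\le\dim\Gamma_{j-d_1}+d_1-1\le n+j-1,$$
a contradiction. The same argument applies at $q$. Neither point is generic in $X$, so $n+j\le2n-2$. ∎

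Under the hypothesis of Theorem C, we therefore have $\dim\Gamma_j<n+j$ for all $j\ge1$.

Let $f$ be a generic point of a free component of degree $d\ge n+2$, with $f(\infty)=x$. Put $y=f(0)$, which is also generic, and let $\tau\le2n$ be the transcendence degree of $k(x,y)$ over $k$. Let $W$ be the component through $f$ of the space of maps sending $(\infty,0)$ to $(x,y)$, taken modulo scaling of $z$. Then
$$\dim W=d+n-\tau-1\ge1 .$$

Embed $X$ in a projective space over $k$, and let $D$ be the degree of our curves there. Choose vectors $\hat x,\hat y$ representing $x,y$, defined over $k(x,y)$. A curve in $W$ is given by a polynomial vector
$$P(z)=\hat xz^D+P_1z^{D-1}+\dots+P_D,\qquad P_D=\mu\hat y .$$
This gives an injective map $\Psi_1=[P_1:\dots:P_D]$ from $W$ to a weighted projective space. Exchanging $0$ and $\infty$ gives a second map $\Psi_2$. Let $Z$ be the closure of the image of $(\Psi_1,\Psi_2)$.

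Both maps extend to two-pointed stable limits, as in Givental's contraction [Gi]. Let $C_1$ be the component carrying the first marked point. Choose a coordinate on it with that point at $\infty$, and with the second marked point, or the node leading to it, at $0$. The limit of $P$ is the polynomial vector of $C_1$ multiplied by $\prod(z-a)^{D_a}$, where $D_a$ is the projective degree of the subtree attached at $a$. By stability, this limit is not $\hat xz^D$. The limit of $\Psi_2$ is described in the same way by the component $C_2$ carrying the second marked point.

The first projection of $Z$ is projective of positive dimension, so the locus $\{\mu=0\}\subset Z$ is nonempty. It has pure codimension one. Take a point $\xi$ of one of its components that is generic over $\overline{k(x,y)}$. Then
$$\operatorname{trdeg}_kk(x,y,\xi)=d+n-2 .\tag{4}$$

Choose a stable limit mapping to $\xi$. Since $\mu=0$, we have $C_1\ne C_2$. Both components are free, because they pass through generic points. We use the following notation.

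- $d_1,d_2$ are the degrees of $C_1,C_2$.
- $j$ is the degree of everything between them, including its side branches.
- $e$ is the total degree of the other subtrees attached to $C_1$ and $C_2$.
- $m$ is the number of these other subtrees whose attaching point maps to a generic point of $X$.

Then $d=d_1+d_2+j+e$. Nonconstant free curves have degree at least two, so $e\ge2m$.

We bound (4) from above. The images of the two inner nodes form a point of $\Gamma_j$. Given this point, each nonconstant two-pointed curve $C_i$ depends on $d_i-1$ parameters. An attaching point with non-generic image is algebraic over these parameters, since $C_i$ lies in no proper $k$-subvariety. Each remaining attaching point adds at most one parameter.

The same count holds if $C_i$ is constant, with $d_i=0$. In that case all its attaching points have generic image, there is at least one of them, and they are taken modulo scaling.

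These data determine $(x,y,\xi)$, so
$$d+n-2\le\dim\Gamma_j+(d_1-1)+(d_2-1)+m .$$
Hence $\dim\Gamma_j\ge n+j+e/2$, which forces $j=e=0$. By stability, the limit is $C_1\cup C_2$ and both components are nonconstant. ∎

## 7. Proof of Theorem D

**(1)** Let $X\subset\mathbb P^L$ be defined by forms $F_a$ of degrees $\delta_a$, and let $\iota=L+1-\sum\delta_a\ge2$ be its index. Put
$$Z_e=\{P=\hat xz^e+\text{lower terms}\ :\ F_a(P)=0\text{ for all }a\}.$$
This is a weighted cone in $\mathbb A^{(L+1)e}$, cut out by $e\sum\delta_a$ equations.

The polynomial vectors without a common factor form the smooth space $R_e$, of dimension $\iota e$. Those with a common factor of degree $m$ form a set of dimension at most $\iota(e-m)+m$, because every curve through $x$ is free. Therefore $Z_e$ is a complete intersection in which $R_e$ is dense. By Hartshorne's theorem [Ha], it is connected in codimension one.

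If $\iota\ge3$, then $Z_e\setminus R_e$ has codimension at least two. So $R_e$ is connected, and $S=\mathbb N$.

Let $\iota=2$, and let $s$ be a component of $R_e$. If it is the only one, then $s=e\ell$ for a line $\ell$ through $x$. Otherwise its closure meets another component in codimension one. The closure then contains $(z-a)P'$ for all $a$ and all $P'$ in some component $t$ of $R_{e-1}$.

Choose $P'$ and $a$ so that $P'(a)$ is a generic point of $X$. The corresponding stable limit is $P'$ with a free line attached. By Lemma 2.2, $s=t+\ell$ for some line $\ell$.

In both cases $S$ is generated by lines, and the proof of Theorem B applies.

**(2)** Let $X\subset\mathbb P^L$ be general of index one and codimension $c\le2$. We verify the hypothesis of Theorem C. It suffices to consider chains of distinct curves, each parametrized birationally, of total degree $e\le n-2$.

Suppose such a chain $C$ spans a $\mathbb P^r$. The two-pointed chains of this type in $\mathbb P^L$ form a family of dimension at most
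$$(r+1)(L-r)+(r+1)e+r-1=(L+1)e+L-1-(L-r)(e-r).$$

Since $C$ is reduced and connected, its general hyperplane section consists of $e$ points spanning $\mathbb P^{r-1}$. Their Hilbert function in degree $l\ge1$ is at least $\min(e,r+l-1)$. The number of conditions that $C$ imposes on forms of degree $\delta$ is therefore at least
$$1+\sum_{l=1}^{\delta}\min(e,r+l-1)\ \ge\ \delta e+1-\binom{e-r+1}{2}.$$
We have $c\binom{e-r+1}2\le(L-r)(e-r)$. So on a general $X$, these two-pointed chains form a family of dimension at most $e+n-1$. Thus $\dim\Gamma_j<n+j$, and Theorems C and B apply.

**(3)** Here $n=5$ and $-K=3h_1+h_2$, where $h_1,h_2$ are the pullbacks of the hyperplane classes under the projections $\pi_x,\pi_y$. A connected curve of degree at most three lies in a fibre of one projection. All fibres have dimension two, so $\dim\Gamma_3\le7$.

A connected curve of degree at most two lies in a fibre of $\pi_x$. The following table bounds the contributions to $\Gamma_1$ and $\Gamma_2$.

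| Fibre | Dimension of base stratum | Contribution to $\Gamma_1$ | Contribution to $\Gamma_2$ |
|---|---|---|---|
| smooth cubic surface | $3$ | $3+2$ | $3+3$ |
| cone over a smooth cubic curve | $2$ | $2+3$ | $2+4$ |
| union of planes | $\le1$ | $1+4$ | $1+4$ |

So $\dim\Gamma_1\le5$ and $\dim\Gamma_2\le6$. Theorems C and B give a unique Manin component in each bidegree $(a,b)$ with $a,b\gg0$.

Any other free component lifts to a dominant thin map $\pi:Y\to X_{BT}$ with $(K_Y-\pi^*K)\cdot C=0$. Such a map is an $a$-cover. Gao proved that $X_{BT}$ has no adjoint rigid $a$-cover [Gao, Theorem 3.9]. Hence the Iitaka fibration of $K_Y-\pi^*K$ is nontrivial, and it contracts $C$.

Its general fibres map to a covering family of proper adjoint rigid subvarieties with Fujita invariant one [Gao, §2.3]. By [Gao, Proposition 3.6], these lie in fibres of $\pi_x$ or $\pi_y$. This forces $ab=0$, so there is no other free component.

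**(4)** By Lemma 6.1, a minimal $j\ge1$ violating the hypothesis of Theorem C would satisfy $n+j\le n/2+n/2$. This is impossible, so Theorems C and B apply. ∎
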